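\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\BH{\mathbb H}
\def\calR{\mathcal R}
\def\calM{\mathcal M}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\e{\varepsilon}
\def\tq{\tilde q}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\gr{\operatorname{gr}}
\def\Li{\operatorname{Li}}
\def\Vol{\operatorname{Vol}}

\begin{document}

\title[Modular tails of alternating links]{A volume gap for the tail of the colored Jones polynomial and the classification of modular tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

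\begin{abstract}
We determine all alternating links whose colored Jones polynomial has a modular tail. The tail is a product of unary theta and false theta series exactly when the reduced Tait graph is glued from polygons, and it is a modular form exactly when these polygons are odd. Every other tail grows exponentially near some root of unity, at a rate no smaller than the hyperbolic volume of the figure-eight knot. The proof rests on a general lower bound for the growth of a Nahm sum by the volume of an angle structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The tail of an alternating link}

As the color increases, the lowest coefficients of the colored Jones polynomial of an alternating link stabilize to a series in $1+q\BZ[[q]]$, called the \emph{tail}. This was conjectured by Dasbach--Lin \cite{DL} and proven by Armond \cite{Ar} and Garoufalidis--L\^e \cite{GL}. Garoufalidis--Vuong \cite{GV1} proposed a form of stability for all knots and all simple Lie algebras, and found theta series in the tails of torus knots. Our purpose is to decide when the tail of an alternating link is a function of that kind.

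We normalize the tail of the unknot to be $1$. The tail of a non-split alternating link depends only on its reduced Tait graph $G$, which may be any connected simple planar graph, and we denote it by $\Phi_G$. For $b\geq3$ let
$$
h_b(q)=\sum_{n\in\BZ}\epsilon_b(n)\,q^{bn(n+1)/2-n},\qquad
\epsilon_b(n)=\begin{cases}(-1)^n& b\text{ odd},\\ \operatorname{sgn}(n+\frac12)& b\text{ even}.\end{cases}
$$
This is a theta series for odd $b$ and a false theta series for even $b$. Armond--Dasbach \cite{AD1,AD2} proved the following (see also \cite{GL,GV2}).
\begin{itemize}
\item[(T1)] $\Phi_G=1$ if $G$ is an edge, and $\Phi_G=h_b$ if $G$ is a $b$-gon.
\item[(T2)] $\Phi_{G_1\cup G_2}=\Phi_{G_1}\Phi_{G_2}$ if $G_1\cap G_2$ is a vertex or an edge.
\end{itemize}

Call a graph \emph{irreducible} if it is $2$-connected, has at least three vertices, and remains connected when the two ends of any edge are deleted. By cutting repeatedly along vertices and edges, we can split $G$ into \emph{pieces} that are single edges or irreducible. We call $G$ a \emph{polygon tree} if it splits into edges and polygons. The tail of a polygon tree is a product of series $h_b$.

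\subsection{Which tails are modular?}

Zagier asked for the modular and asymptotic properties of tails; see \cite[Sec.~1]{GL}. Many tails in the knot tables have been identified as products of the $h_b$ \cite{An,KO,BO}. The first knot that resists is $8_5$ \cite{GV2}. Osburn--Storzer \cite{OS} proved a product formula for a class of arborescent links, and gave numerical evidence towards a classification.

Negative results have been confined to examples. The most recent ones, by Jennings-Shaffer--Uncu \cite[Sec.~6]{JU}, show that the tail of $8_5$ and seven pretzel tails are not modular, by computing the asymptotics of sums with positive terms. Garoufalidis--Zagier \cite{GZ} discovered that the volume of the figure-eight knot governs the asymptotics of the tail of the tetrahedral spin network. We will see that this number is a lower bound for the growth of every tail that is not a product of the $h_b$.

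\subsection{The growth rate}

Put $q=e^{2\pi i\tau}$, and view a $q$-series as a function on the upper half-plane $\BH$.

\begin{definition}
The \emph{growth rate} of a holomorphic function $f$ on $\BH$ is
$$
\gr(f)=\sup_{g\in \mathrm{SL}_2(\BZ)}\ \limsup_{\chi\downarrow0}\ \limsup_{N\to\infty}\ \frac{2\pi}{N}\log^+\bigl|f\bigl(g(-Ne^{-i\chi})\bigr)\bigr|\in[0,\infty].
$$
\end{definition}

For $g(\tau)=-1/\tau$ the argument of $f$ is $e^{i\chi}/N$. Thus $\gr(f)$ is the analogue for $q$-series of the limit in the Volume Conjecture, taken over all roots of unity.

We have $\gr(f_1+f_2)\le\max(\gr f_1,\gr f_2)$ and $\gr(f_1f_2)\le\gr f_1+\gr f_2$. So the functions of growth rate zero form a ring. It contains:
\begin{itemize}
\item the powers $q^c$ for $c\in\BR$;
\item every power series whose coefficients are bounded by $e^{o(\sqrt n)}$, since such a series is bounded by $e^{o(1/\Im\tau)}$ near the real axis;
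\item every weakly holomorphic modular form $f$ on a subgroup of finite index, of any real weight and unitary multiplier, since $|f(g(-Ne^{-i\chi}))|\le N^Ce^{CN\sin\chi}$ for large $N$;
\item every mock theta function, since its completion obeys the last bound and differs from it by a function of polynomial growth.
\end{itemize}
In particular it contains $(q)_\infty^{\pm1}$, where $(x;q)_n=\prod_{j=0}^{n-1}(1-xq^j)$ and $(q)_n=(q;q)_n$. We call $f$ \emph{modular} if some $q^cf$ is a weakly holomorphic modular form as above.

\subsection{Our results}

Let $\Lambda$ be the Lobachevsky function. The figure-eight knot has volume $\Vol(4_1)=6\Lambda(\pi/3)=2.0298\ldots$

\begin{theorem}\label{thm.gap}
Split a connected simple planar graph $G$ into pieces, and suppose that $m$ of them are neither edges nor polygons. Then
$$
\gr(\Phi_G)\ \geq\ m\Vol(4_1).
$$
\end{theorem}

\begin{theorem}\label{thm.class}
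For a connected simple planar graph $G$, the following are equivalent.
\begin{itemize}
\item[(a)] $G$ is a polygon tree.
\item[(b)] $\Phi_G$ is a product of series $h_b$.
\item[(c)] The coefficients of $\Phi_G$ grow at most polynomially.
\item[(d)] The coefficients of $\Phi_G$ are bounded by $e^{o(\sqrt n)}$.
\item[(e)] $\gr(\Phi_G)<\Vol(4_1)$.
\end{itemize}
Moreover, $\Phi_G$ is modular if and only if $G$ is a polygon tree all of whose polygons are odd.
\end{theorem}

So if $G$ is not a polygon tree, then $\Phi_G$ is not a polynomial in modular forms, quasimodular forms, mock theta functions and false theta functions. The tail of an $A$-adequate link is also the tail of an alternating link \cite{AD2}, so the equivalence of (b)--(e) holds for those links as well.

Theorem \ref{thm.gap} is deduced from Theorem \ref{thm.nahm}, which applies to Nahm sums with signs and with indefinite quadratic forms. We do not compute the asymptotics of such a sum $f$. We show instead that $f(-1/\tau)$ is a linear combination of finitely many of the values $f(-1/(\tau+j))$, $j\geq1$, with exponentially small coefficients. Since $f(-1/\tau)$ is close to $1$, one of these values must be exponentially large.

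\begin{remark}
The method gives a lower bound only. It shows that the growth occurs at a cusp $-1/j$, but it does not determine $j$. For $G=K_4$ the bound agrees with the rate found in \cite{GZ}.
\end{remark}

\subsection{A sample of tails}

The formulas below are instances of Proposition \ref{prop.root}.

\begin{example}
The complete bipartite graph $K_{2,s}$ has tail
$$
\Phi_{K_{2,s}}=(q)_\infty^s\sum_{k\geq0}\frac{q^k}{(q)_k^s}.
$$
For $s=2$ this is $h_4$. For $s\geq3$, Theorem \ref{thm.nahm} with $s$ copies of the angles $(\frac\pi2-\frac\pi s,\frac{2\pi}s,\frac\pi2-\frac\pi s)$ gives $\gr(\Phi_{K_{2,s}})\geq2s\Lambda(\pi/s)$.
\end{example}

\begin{example}
The Borromean rings have tail
$$
\Phi_{K_4}=(q)_\infty^3\sum_{k\geq0}(-1)^k\frac{q^{k(3k+1)/2}}{(q)_k^3}.
$$
Every $3$-connected planar graph is irreducible. So is every graph formed by three or more paths of length at least two with common ends; the lengths $3,3,2$ give the knot $8_5$. None of these graphs has a modular tail.
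\end{example}

\section{The tail as a Nahm sum}

\subsection{Nahm sums and angle structures}

A \emph{Nahm datum} consists of nonzero linear forms $x_1,\dots,x_n$, a linear form $B$ and a symmetric bilinear form $A$ on $\BZ^d$, all with integer values. Write $A(k)=A(k,k)$ and $C=\{k\in\BR^d: x_c(k)\geq0\text{ for all }c\}$. We require:
\begin{itemize}
\item[(N1)] some $k_0\in\BZ^d$ has $x_c(k_0)>0$ for all $c$;
\item[(N2)] $A\geq0$ on $C$, and $B>0$ on $C\setminus\{0\}$;
\item[(N3)] $A(k)\equiv B(k)\bmod 2$ for $k\in\BZ^d$.
\end{itemize}
By (N2), $C$ contains no line, so the $x_c$ span the dual of $\BR^d$. The \emph{Nahm sum} of the datum is
\begin{equation}\label{eq.nahm}
f(\tau)=\sum_{k\in\BZ^d}(-1)^{B(k)}q^{(A(k)+B(k))/2}\prod_{c}(q^{1+x_c(k)};q)_\infty .
\end{equation}
Only points of $C$ contribute. Hence $f$ is holomorphic on $\BH$ and $f=1+O(q)$.

The next definition is modeled on the angle structures of Casson and Rivin \cite{Ri}.

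\begin{definition}
An \emph{angle structure} is a pair $(u,\b)\in\BR^d\times\BR^n$ such that the angles
$$
\a_c=x_c(u),\qquad \b_c,\qquad \g_c=\pi-\a_c-\b_c
$$
are nonnegative. It is \emph{strict} if they are positive. Its \emph{holonomy} and its \emph{volume} are
$$
\frac1{2\pi}\Bigl(A(u,\cdot)+\sum_c\b_cx_c\Bigr)
\qquad\text{and}\qquad
\sum_c\bigl(\Lambda(\a_c)+\Lambda(\b_c)+\Lambda(\g_c)\bigr).
$$
It is \emph{balanced} if its holonomy is $B/2$.
\end{definition}

Let $\calR=\{\Re\tau>0\}$ and $\Sigma_\delta=\{0<|\tau|<\delta,\ 0\le\arg\tau<\delta\}$. We call a function $\lambda$ \emph{$V$-small} if for every $\e>0$ there is $\delta>0$ such that
$$
|\lambda(\tau)|\le\exp\Bigl(-\frac{V-\e}{2\pi|\tau|}\Bigr)\qquad\text{on }\Sigma_\delta .
$$
This property is preserved by sums, and by multiplication with functions that are meromorphic at $\tau=0$. The following theorem is proven in Section \ref{sec.nahm}.

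\begin{theorem}\label{thm.nahm}
Suppose that a Nahm datum with $d\geq1$ has a balanced angle structure of volume $V$. Then there are $V$-small meromorphic functions $\lambda_1,\dots,\lambda_R$ on $\calR$ such that
\begin{equation}\label{eq.rec}
f\Bigl(-\frac1\tau\Bigr)=\sum_{j=1}^R\lambda_j(\tau)\,f\Bigl(-\frac1{\tau+j}\Bigr)\qquad\text{on }\calR\cap\BH .
\end{equation}
Consequently $\gr(f)\geq V$.
\end{theorem}

\subsection{The Garoufalidis--L\^e formula}

Let $G\subset S^2$ be a connected plane graph with $E$ edges and without loops or bridges. Let $l_p$ be the length of a face $p$. A \emph{corner} $c=(p,v)$ is an occurrence of a vertex $v$ on the boundary of $p$. The next and the previous corner of $p$ are denoted by $c^+$ and $c^-$.

A \emph{state} assigns integers $a_p$ to the faces and $b_v$ to the vertices. Put
\begin{equation}\label{eq.data}
x_{(p,v)}=a_p+b_v,\qquad A=\sum_cx_cx_{c^+},\qquad B=2\sum_vb_v+\sum_p(l_p-2)a_p .
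\end{equation}
Each edge is traversed once in each direction by the faces. It follows that $A(k,k')=\sum_cx_{c^-}(k)x_c(k')$ is a symmetric bilinear form, and that $A\equiv\sum_p l_pa_p\equiv B\bmod2$.

Fix a face $p_0$. A state is \emph{admissible} if $a_{p_0}=0$ and all $x_c\geq0$. In this notation, \cite[Thm.~1.10]{GL} reads
\begin{equation}\label{eq.GL}
\frac{\Phi_G}{1-q}=(q)_\infty^E\sum_{\text{admissible}}\frac{(-1)^Bq^{(A+B)/2}}{\prod_c(q)_{x_c}} .
\end{equation}

For the rest of this section, $G$ is simple and $2$-connected, with at least three vertices.

\begin{lemma}\label{lem.B}
A nonzero admissible state has $B>0$, and $B\geq2b_v$ for every vertex $v$.
\end{lemma}

\begin{proof}
Give each vertex weight $1$ and each face weight $1-l_p/2$. The total weight is $2$. Let $X_s$ consist of the vertices with $b_v\geq s$ and the faces with $-a_p\geq s$, and let $w_s$ be its weight. Then
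$$
\frac B2=\sum_{s\geq1}w_s+\sum_{s\le0}(w_s-2).
$$
If $X_s$ contains no face, then $w_s$ is its number of vertices.

Suppose that $X_s$ contains a face. By admissibility, $X_s$ contains the vertices of its faces. Let $|X_s|\subset S^2$ be the union of its vertices and closed faces, and let $\rho$ be the number of complementary regions. Then $w_s=\chi(|X_s|)+e/2$, where $e$ counts the edges that have a face of $X_s$ on exactly one side. Alexander duality gives $\chi(|X_s|)\geq2-\rho$. The mod $2$ boundary of each complementary region is a nonzero cycle made of such edges, so $e\geq3\rho$. Hence $w_s\geq2+\rho/2$.

Since $p_0\in X_s$ for $s\le0$, all terms in the formula for $B/2$ are nonnegative, and those with $1\le s\le b_v$ are at least $1$. If $B=0$, then $X_1$ is empty and $|X_0|=S^2$, so the state is zero.
\end{proof}

\subsection{Removing a vertex}

We need a smaller sum than \eqref{eq.GL}. Choose a vertex $r$, the \emph{root}. Call a state \emph{pinned} if it vanishes at $r$, at the neighbors of $r$, and at the faces that contain $r$. Restrict the forms \eqref{eq.data} to the lattice of pinned states, and discard the $x_c$ that become zero.

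The result is a Nahm datum. For (N1), set all free variables equal to $1$. Condition (N2) follows from Lemma \ref{lem.B}, with $p_0$ a face at $r$, because $C$ is a rational cone. Denote the Nahm sum by $f_{G,r}$. Sums over such states occur in the formula for the second order tail in \cite[Thm.~1.14]{GL}.

\begin{proposition}\label{prop.root}
For every root $r$,
$$
\Phi_G=(q)_\infty^{E-\deg r}\sum_{\text{\rm pinned, }x_c\geq0}\frac{(-1)^Bq^{(A+B)/2}}{\prod_c(q)_{x_c}} .
$$
In particular, $\Phi_G/f_{G,r}$ is an integer power of $(q)_\infty$.
\end{proposition}

\begin{proof}
Choose $p_0$ to contain $r$. Let $q^jT_j$ be the part of the right side of \eqref{eq.GL} with $b_r=j\geq0$. By Lemma \ref{lem.B}, $T_j\in\BZ[[q]]$.

Join two copies of $G$ at $r$, merging the two faces $p_0$. Equation \eqref{eq.GL} for $G$ and for this new graph, together with (T2), gives
$$
\sum_jq^jT_j=\frac{\Phi_G}{1-q},\qquad \sum_jq^jT_j^2=\frac{\Phi_G^2}{1-q}.
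$$
Hence $\sum_jq^j(T_j-\Phi_G)^2=0$. A nonzero square has a positive lowest coefficient, so $T_j=\Phi_G$ for all $j$.

Now consider an admissible state with $b_r=j$ and $A<j$. If a face $p$ at $r$ has $a_p\geq0$, then $x_{(p,r)}\geq j$. So $x_{(p,w)}=0$ for both vertices $w$ that are next to $r$ on $p$. For $p=p_0$ this gives $b_w=0$. The following face $p_1$ around $r$ shares such a vertex $w$ with $p_0$. Thus $a_{p_1}=x_{(p_1,w)}\geq0$, and then $a_{p_1}=0$. Continuing around $r$, we find that the state is pinned, apart from the value $b_r=j$.

The remaining states have $A\geq j$, and by Lemma \ref{lem.B} they contribute $O(q^{j/2})$ to $T_j$. For the states just described, the corners at $r$ contribute $(q)_j^{-\deg r}$, and $A$ and $B-2j$ do not depend on $j$. Let $j\to\infty$.
\end{proof}

Section \ref{sec.angles} proves the next theorem by a case analysis.

\begin{theorem}\label{thm.angles}
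Every irreducible simple plane graph $G$ has a root whose Nahm datum has a balanced angle structure. Its volume can be taken to be $0$ if $G$ is a polygon, and $\Vol(4_1)$ otherwise.
\end{theorem}

\section{Proof of Theorems \ref{thm.gap} and \ref{thm.class}}

Here we assume Theorems \ref{thm.nahm} and \ref{thm.angles}.

\begin{proof}[Proof of Theorem \ref{thm.gap}]
We may assume $m\geq1$. Root the irreducible pieces of $G$ as in Theorem \ref{thm.angles}, and take the direct sum of their Nahm data. Nahm sums multiply and volumes add. So the resulting Nahm sum $f$ has $\gr(f)\geq m\Vol(4_1)$ by Theorem \ref{thm.nahm}. By (T1), (T2) and Proposition \ref{prop.root}, $f$ is $\Phi_G$ times an integer power of $(q)_\infty$. Hence $\gr(f)\le\gr(\Phi_G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.class}]
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d)$\Rightarrow$(e) follow from the introduction, and Theorem \ref{thm.gap} gives (e)$\Rightarrow$(a). A product of series $h_b$ with odd $b$ is modular.

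Conversely, let $\Phi_G$ be modular. Then $\gr(\Phi_G)=0$, so $G$ is a polygon tree. We exclude even polygons by the usual asymptotic test \cite{VZ}. For a modular series $h$, the expansion at the cusp $0$ shows that $\log|h(e^{-t})|$ is a linear combination of $t^{-1},\log t,1,t$, up to an exponentially small error as $t\downarrow0$. In particular there is no term $t^2$.

For $k\geq2$ we have $q^{(k-1)^2/4k}h_{2k}=\sum_{j\geq1}\psi(j)q^{j^2/4k}$, where $\psi$ is periodic and $\sum_j\psi(j)e^{-jy}=\sinh y/\sinh ky$. Write this quotient as $\sum_ic_iy^{2i}/(2i)!$. Then $\sum_j\psi(j)e^{-j^2s}\sim\sum_ic_i(-s)^i/i!$ as $s\downarrow0$; see \cite{LZ}. It follows that the coefficient of $t^2$ in $\log h_{2k}(e^{-t})$ is
$$
\frac{(k^2-1)(4k^2-1)}{360k^2}>0 .
$$
These coefficients add over the even polygons of $G$, and the odd polygons contribute zero. So $G$ has no even polygon.
\end{proof}

\section{Some lemmas about a state integral}

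In this section and the next two, we fix a Nahm datum with $d\geq1$.

\subsection{The quantum dilogarithm}

For $\tau\in\calR$ put $\tq=e^{-2\pi i/\tau}$ and $\kappa=\Re(\sqrt\tau+1/\sqrt\tau)>0$. Every complex number or vector $z$ has a unique decomposition
$$
z=(1+\tau)z'+i\sqrt\tau\,z''\qquad\text{with $z',z''$ real}.
$$
For example, $\tau'=|\tau|/(1+|\tau|)$.

We use Faddeev's quantum dilogarithm \cite{Fa} in the normalization
\begin{equation}\label{eq.int}
\log\varphi(z)=-\int\frac{e^{zy}}{(e^y-1)(e^{\tau y}-1)}\frac{dy}y\qquad(0<z'<1).
\end{equation}
The contour is the line $\tau^{-1/2}\BR$, with a detour above $0$. In the notation of \cite[App.~A]{AK}, $\varphi(z)=1/\Phi_{\sqrt\tau}\bigl(i(z-\frac{1+\tau}2)/\sqrt\tau\bigr)$, and the following facts can be found there. The function $\varphi$ is meromorphic, with poles only at $-j-k\tau$ for integers $j,k\geq0$. It tends to $1$ as $z''\to+\infty$, locally uniformly in $z'$ and $\tau$. It satisfies
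\begin{align}
\varphi(z+\tau)&=(1-e^{2\pi iz})\varphi(z),\label{eq.shift}\\
\varphi(z)\varphi(1+\tau-z)&=\exp\Bigl(\pi i\,\frac{z^2-(1+\tau)z}\tau+\pi i\,\frac{\tau+3+\tau^{-1}}6\Bigr),\label{eq.inv}\\
\varphi(z)&=\frac{(\tq e^{2\pi iz/\tau};\tq)_\infty}{(e^{2\pi iz};q)_\infty}\qquad(\Im\tau>0).\label{eq.prod}
\end{align}

\begin{lemma}\label{lem.phi}
Let $\a>0$ and $\b,\g\geq0$ have sum $\pi$. Let $z'=\a/2\pi$ and $z''=t$.
\begin{itemize}
\item[(a)] We have $\log|\varphi(z)|\le\b\kappa t+O(1)$, uniformly in $t,\b$ and locally uniformly in $\a,\tau$.
\item[(b)] For every $\e>0$ there is $\delta>0$ such that, whenever $\tau\in\Sigma_\delta$ and $\a\geq4\pi|\tau|$,
$$
\log|\varphi(z)|\le\b\kappa t-\frac{\Lambda(\a)+\Lambda(\b)+\Lambda(\g)-\e}{2\pi|\tau|}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Equation \eqref{eq.inv} gives
\begin{equation}\label{eq.inv2}
\log|\varphi(z)|+\log|\varphi(1+\tau-z)|=(\pi-\a)\kappa t+O\bigl(|\Im(\tau+\tau^{-1})|\bigr).
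\end{equation}
So $\log|\varphi(z)|=(\pi-\a)\kappa\min(t,0)+O(1)$, which implies (a).

For (b), put $N=1/|\tau|$ and $\rho=-2\pi\kappa t/N$. Let $o(N)$ denote a quantity whose ratio to $N$ tends to zero with $\delta$, uniformly in all other variables. We claim that
\begin{equation}\label{eq.Li}
\log|\varphi(z)|=-\frac N{2\pi}\Im\Li_2(e^{\rho+i\a})+o(N).
\end{equation}

First let $t\geq0$, and allow any $\a$ with $2|\tau|\le\a/2\pi\le1-2|\tau|$. In \eqref{eq.int}, take the detour to be a half-circle of radius $1$. The difference $1/(e^{\tau y}-1)-1/(\tau y)$ is bounded on the contour. The function $e^{zy}/(e^y-1)$ is bounded on the half-circle, and is $O(e^{-|\tau y|/2})$ on the two rays. Hence
$$
\log\varphi(z)=-\frac1\tau\int\frac{e^{zy}}{e^y-1}\frac{dy}{y^2}+O(\log N)=-\frac{\Li_2(e^{2\pi iz})}{2\pi i\tau}+O(\log N).
$$
The function $\Li_2(e^{2\pi iz})$ is uniformly continuous on $\Im z\geq0$ and tends to $0$ as $\Im z\to\infty$. Also $|2\pi iz-\rho-i\a|=O(\delta)(1+|\rho|)$. This proves \eqref{eq.Li} for $t\geq0$.

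The case $t<0$ follows from the first case applied to $1+\tau-z$, from \eqref{eq.inv2}, and from the inversion formula
$$
\Im\Li_2(e^{\rho+i\a})+\Im\Li_2(e^{-\rho-i\a})=(\pi-\a)\rho .
$$

The $\rho$-derivative of $\Im\Li_2(e^{\rho+i\a})$ is the angle at $1$ of the triangle with vertices $0,1,e^{\rho+i\a}$. This angle increases from $0$ to $\pi-\a$. So for $\b,\g>0$, the function $\Im\Li_2(e^{\rho+i\a})-\b\rho$ is smallest when the triangle has angles $\a,\b,\g$. Its value there is the Bloch--Wigner dilogarithm of $e^{\rho+i\a}$, which equals $\Lambda(\a)+\Lambda(\b)+\Lambda(\g)$. The resulting lower bound extends to $\b\g=0$ by continuity. Substituting it into \eqref{eq.Li} gives (b).
\end{proof}

\subsection{The state integral}

Let $P$ be the set of holonomies of strict angle structures. It is convex, it is nonempty by (N1), and it is open because the $x_c$ span. Let $\Omega$ be the set of pairs $(\nu,\tau)$, where $\tau\in\calR$ and $\nu$ is a complex linear form with $\nu'\in P$. For $(\nu,\tau)\in\Omega$, choose a strict structure $(u,\b)$ with holonomy $\nu'$, and set
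$$
Z(\nu,\tau)=\int_{\Gamma}S(z)e^{2\pi i\nu(z)/\tau}dz,\qquad
S(z)=e^{-\pi iA(z)/\tau}\prod_c\varphi(x_c(z)),
$$
where $\Gamma=\{z\in\BC^d:z'=u/2\pi\}$. Angles are used to place the contour in the same way in \cite{AK,BGP}.

For $z\in\Gamma$ with $z''=t$, the definition of holonomy gives
\begin{equation}\label{eq.gauss}
\log\bigl|e^{-\pi iA(z)/\tau+2\pi i\nu(z)/\tau}\bigr|=-\kappa\sum_c\b_cx_c(t)-\kappa\nu''(u)+O\bigl(|\Im(\tau+\tau^{-1})|\bigr).
\end{equation}
Suppose that all angles are at least $\sigma>0$. Apply Lemma \ref{lem.phi}(a) with $\b_c$ replaced by $\b_c-\sigma\operatorname{sgn}x_c(t)$. This shows that the integrand is $O(e^{-\sigma\kappa\sum_c|x_c(t)|})$. Exponential decay persists under small changes of $u,\nu,\tau$. The strict structures of a given holonomy form a convex set, so by Cauchy's theorem $Z$ does not depend on the choice of $(u,\b)$. Thus $Z$ is holomorphic on $\Omega$.

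We also need twisted versions of the Nahm sum. For $\tau\in\BH$ and $\mu\in\BZ$, put
$$
F_\mu(z)=e^{\pi iA(z)/\tau-2\pi i\nu(z)/\tau}\prod_c(q^\mu e^{2\pi ix_c(z)};q)_\infty,\qquad
H_\mu(\nu,\tau)=\sum_{k\in\BZ^d}F_\mu(\tau k).
$$
We use $H_\mu$ only for $\mu\geq1$. Its nonzero terms have $k+\mu k_0\in C$, and hence $A(k)\geq-O(1+|k|)$. So the series converges absolutely when $-\Im\nu$ lies deep enough in the dual cone of $C$. For $\mu=1$ it is enough that $-\Im\nu>0$ on $C\setminus\{0\}$. In particular, $H_1(\nu/\tau,-1/\tau)$ is holomorphic near $\nu=\nu_0$, where
\begin{equation}\label{eq.nu0}
\nu_0=(1+\tau)B/2,\qquad H_1(\nu_0/\tau,-1/\tau)=f(-1/\tau).
\end{equation}

\subsection{Recursions and meromorphic continuation}

Let $U=(e^{2\pi i\nu_1},\dots,e^{2\pi i\nu_d})$, where $\nu_1,\dots,\nu_d$ are the coordinates of $\nu$.

\begin{lemma}\label{lem.rec}
For every nonzero integral linear form $e$ there are Laurent polynomials $p_0,\dots,p_D$ in $U$ and $q^{1/2}$, with $p_0p_D\ne0$, such that
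$$
\sum_{j=0}^Dp_j\,Z(\nu+j\tau e,\tau)=0
$$
whenever all the points involved lie in $\Omega$. Each $H_\mu$ satisfies a recursion of the same form where the series converge.
\end{lemma}

\begin{proof}
We use the counting argument of \cite{WZ}. Put $S_j(z)=S(z)e^{2\pi ije(z)}$, and consider the functions $S_j(z-\tau m)$ for $0\le j\le D$ and $m\in\BZ^d\cap[0,D]^d$. Choose an integer multiple $m_0$ of $k_0$, of size $O(D)$, such that $x_c(m_0-m)\geq0$ for all these $m$ and all $c$.

By \eqref{eq.shift}, each of these $(D+1)^{d+1}$ functions is $S(z-\tau m_0)$ times a Laurent polynomial of degree $O(D)$ in the $d$ variables $e^{2\pi iz_i}$, with coefficients in $\BZ[q^{\pm1/2}]$. So for large $D$ there is a nontrivial relation
$$
\sum_{j,m}c_{jm}S_j(z-\tau m)=0,\qquad c_{jm}\in\BZ[q^{\pm1/2}].
$$

Let $\tau$ be small and $\nu'$ close to a fixed point of $P$, so that one contour $\Gamma$ serves for all $Z(\nu+j\tau e,\tau)$. Multiply the relation by $\exp\bigl((2\pi i\nu(z)+\e\sum_i z_i^2)/\tau\bigr)$ and integrate over $\Gamma+\tau m_0$. In the term with index $m$, move the contour to $\Gamma+\tau m$. No pole is crossed, because $x_c(z-\tau m)'$ stays positive, and the Gaussian factor dominates at infinity. Substituting $z\mapsto z+\tau m$ and letting $\e\downarrow0$, we get
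$$
\sum_{j,m}c_{jm}U^mZ(\nu+j\tau e,\tau)=0 .
$$
Discard the vanishing coefficients at both ends and shift $\nu$. Since $P$ is convex, the set where all points lie in $\Omega$ is connected, and the relation holds on all of it.

For $H_\mu$, each function $U^mq^{-je(k+m)}F_\mu(\tau k+\tau m)$ of $k$ is $F_{\mu+M}(\tau k)$ times a Laurent polynomial of degree $O(D)$ in the $q^{k_i}$, for one fixed $M=O(D)$. Count in the same way and sum over $k$.
\end{proof}

\begin{lemma}\label{lem.cont}
$Z$ extends meromorphically to $\BC^d\times\calR$, and $H_\mu$ extends meromorphically to $\BC^d\times\BH$. Near any compact set, each becomes holomorphic after multiplication by a nonzero Laurent polynomial in $U$ and $q^{1/2}$.
\end{lemma}

\begin{proof}
For $H_\mu$, iterate the recursion with $e=-B$. This moves any compact set into the region of convergence.

For $Z$, fix an open cube in $P$ with center $\nu_c$, and write $\nu=(1+\tau)\nu_c+\xi$. Let $\tau$ range over a closed disc $\mathcal D_0\subset\calR$ close to $0$. Then the recursions in the $d$ coordinate directions fit inside the cube, since one step changes $\nu'$ by $\tau'e$. Solving them for their first and last terms extends $Z$, one coordinate at a time. So for every $\rho$ there is a Laurent polynomial $p_\rho\neq0$ such that $p_\rho Z$ is holomorphic for $|\xi|_\infty\le\rho$ and $\tau\in\mathcal D_0$.

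To reach all $\tau$ we use Hartogs' argument. Let $\mathcal D$ be a relatively compact disc in $\calR$ that contains $\mathcal D_0$ and a given compact set $K$. There is $\rho_0>0$ such that $Z$ is holomorphic for $|\xi|_\infty\le\rho_0$ and $\tau\in\overline{\mathcal D}$. The Taylor coefficients of $p_\rho Z$ of degree $j$ in $\xi$ are holomorphic on $\mathcal D$. They are $O(\rho_0^{-j})$ on $\mathcal D$ and $O(\rho^{-j})$ on $\mathcal D_0$. By the two-constants theorem they are $O((\rho^\theta\rho_0^{1-\theta})^{-j})$ on $K$, where $\theta>0$ does not depend on $\rho$. Let $\rho\to\infty$.
\end{proof}

\section{A bilinear identity}

Garoufalidis--Kashaev \cite{GK} factor one-dimensional state integrals into $q$-series and $\tq$-series; see also \cite{GZ,GW}. We need an identity in the opposite direction, valid in every dimension, that expresses one $\tq$-series through state integrals. It is analogous to the twisted period relations of \cite{CM}.

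\begin{proposition}\label{prop.bil}
There are $\mu\geq1$, finitely many $r_i\in\BZ[q^{\pm1}]$, and integral linear forms $e_i,\hat e_i$ such that, on $\BC^d\times(\calR\cap\BH)$,
$$
H_1(\nu/\tau,-1/\tau)=\sum_ir_i(q)\,H_\mu(\nu+\tau\hat e_i,\tau)\,Z(\nu+\tau e_i,\tau).
$$
\end{proposition}

\begin{proof}
\emph{Step 1: a module with shift operators.} Put
$$
\tilde F(z)=\prod_c(\tq e^{2\pi ix_c(z)/\tau};\tq)_\infty,\qquad K(k,z)=F_\mu(\tau k)\,\frac{\tilde F(z)}{F_\mu(z)},
$$
where $\mu$ will be chosen later. By \eqref{eq.prod}, $\tilde F/F_0$ is the integrand of $Z$. Write $X_j=e^{2\pi iz_j}$, $Y_j=q^{k_j}$ and $\zeta=q^\mu$. For now, treat these and $q$ as indeterminates, and let $\mathcal O$ be their Laurent polynomial ring over $\BZ$. Let
$$
D_M=\prod_c(\zeta Y^{x_c};q)_M\,(\zeta q^{-M}X^{x_c};q)_M,\qquad \calM=\bigcup_{M\geq0}D_M^{-1}\mathcal O .
$$
An element $g\in\calM$ stands for the function $gK$. Note that
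\begin{equation}\label{eq.DM}
D_M^{-1}K=F_{\mu+M}(\tau k)\,\tilde F(z)/F_{\mu-M}(z).
\end{equation}

The simultaneous shifts $k_j\mapsto k_j+1$, $z_j\mapsto z_j+\tau$ fix $\tilde F$. By \eqref{eq.DM} they induce commuting operators $T_j$ on $\calM$, which do not depend on $\nu$. Put
$$
\Delta_j=T_j-1,\qquad L_j=1-Y_j/X_j .
$$
All the operators $\Delta_i,L_j$ commute. The element $T_j(1)$ has the form $\varrho_j(Y)/\varrho_j(X)$ for a rational function $\varrho_j$. So $\Delta_j(1)$ vanishes on $Y=X$, and therefore lies in $\sum_iL_i\calM$.

\emph{Step 2: a cocycle.} Tensor $\calM$ with the exterior algebra on $\eta_1,\dots,\eta_d,\xi_1,\dots,\xi_d$. It carries the anticommuting differentials $\partial_1=\sum_jL_j\eta_j$ and $\partial_2=\sum_j\Delta_j\xi_j$. The $L_j$ form a regular sequence in $\mathcal O$, and $\calM$ is an increasing union of free $\mathcal O$-modules. Hence $\partial_1$ has no cohomology in $\eta$-degree less than $d$.

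Let $\psi_0=\eta_1\cdots\eta_d$. By Step 1, $\partial_2\psi_0$ is in the image of $\partial_1$. So we can solve $\partial_1\psi_{i+1}=-\partial_2\psi_i$ successively, and obtain an element $\psi=\psi_0+\dots+\psi_d$ of degree $d$ with $(\partial_1+\partial_2)\psi=0$.

For $J\subset\{1,\dots,d\}$, let $g_J\in\calM$ be the coefficient of $\eta_J\xi_{J^c}$ in $\psi$. Then $g_{\{1,\dots,d\}}=1$. For $j\notin J$, the coefficient of $\eta_J\eta_j\xi_{J^c}$ in the cocycle equation reads
\begin{equation}\label{eq.cocycle}
L_jg_J\pm\Delta_jg_{J\cup\{j\}}=\sum_{i\in J}L_iy_i+\sum_{i\notin J\cup\{j\}}\Delta_iy_i,
\end{equation}
where the $y_i$ are coefficients of $\psi$, up to sign.

\emph{Step 3: summation and integration.} Choose $M\geq1$ so that $D_M^{-1}\mathcal O$ contains all coefficients of $\psi$ and their images under products of distinct $T_j$. Now set $\mu=M$. By \eqref{eq.DM}, for each such element $g$ the function $gK$ is
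$$
F_{2M}(\tau k)\,S(z)e^{2\pi i\nu(z)/\tau}
$$
times a Laurent polynomial in $q,X,Y$.

By Lemma \ref{lem.cont}, it suffices to prove the proposition on an open set. Take $\tau\in\calR\cap\BH$ small, $\nu'$ close to a fixed point of $P$, and $\nu''$ close to a large negative multiple of $B$. Then all the series below converge geometrically. All the integrands $gK$ are holomorphic, and decay exponentially, on the product $\Pi$ of the closed strips between the coordinate lines of $\Gamma$ and their translates by $\tau$.

For almost every choice of $u$, the distance from $\tau k_j+\BZ$ to the $j$-th line of $\Gamma$ is at least a constant times $(1+k_j^2)^{-1}$. We choose such a $u$. Then $1/L_j=O(1+k_j^2)$ on $\Gamma$. So
$$
I(g)=\sum_{k\in\BZ^d}\int_\Gamma gK\,dz
$$
converges absolutely for each of our elements $g$, also after division by a product of distinct $L_j$. If $L_i$ is not among these denominators, then $I(\Delta_ig)=0$, by a shift of $k_i$ and of the $i$-th contour.

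Put $I_J=I\bigl(\prod_{i\in J}(\Delta_i/L_i)\,g_J\bigr)$. Apply $L_j^{-1}\prod_{i\in J}(\Delta_i/L_i)$ to \eqref{eq.cocycle}, and then apply $I$. Each term on the right contains some $\Delta_i$ without the denominator $L_i$, and so gives zero. Hence $I_J=\pm I_{J\cup\{j\}}$, and
$$
I_\emptyset=\pm I_{\{1,\dots,d\}} .
$$

\emph{Step 4: the two ends.} Expanding $D_Mg_\emptyset$ into monomials shows that $I_\emptyset$ has the form of the right side of the proposition, with the series $H_{2M}$.

In $I_{\{1,\dots,d\}}$, undo the shifts of $k$ by reindexing. What remains is the sum over $k$ of the integrals of $K/\prod_jL_j$ over the product of the boundaries of the strips. The function $1/L_j$ has simple poles at $z_j\in\tau k_j+\BZ$, with residue $1/2\pi i$. So, up to sign, $I_{\{1,\dots,d\}}$ is the sum of $K(k,\tau k-\ell)$ over all $k,\ell\in\BZ^d$ with $\tau k-\ell\in\Pi$. Each $\ell$ occurs for exactly one $k$.

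Finally, $F_M(\tau k)=\tq^{A(\ell)/2+\nu(\ell)}F_M(\tau k-\ell)$, and $\tilde F/F_M$ is holomorphic on $\Pi$. Therefore
$$
K(k,\tau k-\ell)=\tq^{A(\ell)/2+\nu(\ell)}\prod_c(\tq^{1+x_c(\ell)};\tq)_\infty .
$$
The sum of these values is $H_1(\nu/\tau,-1/\tau)$.
\end{proof}

\section{Proof of Theorem \ref{thm.nahm}}\label{sec.nahm}

The factors on the right side of Proposition \ref{prop.bil} may have poles at $\nu_0$, so we approach $\nu_0$ along a line. Fix a real linear form $e_*$ whose coordinates are linearly independent over $\BQ$, and put $\nu=\nu_0+se_*$. No nonzero Laurent polynomial in $U$ and $q^{1/2}$ vanishes identically in $(s,\tau)$. So by Lemma \ref{lem.cont}, all the factors have Laurent expansions at $s=0$, with finite principal parts and with coefficients that are meromorphic in $\tau$.

\begin{lemma}\label{lem.small}
For every integral linear form $e$, each Laurent coefficient in $s$ of $Z(\nu_0+\tau e+se_*,\tau)$ is $V$-small.
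\end{lemma}

\begin{proof}
Let $\vartheta$ be the balanced structure of volume $V$. Choose a rational point $\nu_*\neq B/2$ of $P$, and a positive integer $l$ such that $e_0=l(\nu_*-B/2)$ is integral. For any $j_0$, iterating Lemma \ref{lem.rec} expresses $Z(\nu,\tau)$ through finitely many $Z(\nu+j\tau e_0,\tau)$ with $j\geq j_0$. The coefficients are rational in $U$ and $q^{1/2}$. Their Laurent coefficients in $s$ are rational in $q^{1/2}$, and hence meromorphic at $\tau=0$.

By Cauchy's estimate, it is now enough to show that for every large fixed $j$ the function $Z(\nu,\tau)$ is holomorphic and $V$-small, uniformly for
$$
\nu=\nu_0+\tau(e+je_0)+se_*,\qquad|s|\le|\tau| .
$$
For such $\nu$ and small $\tau$, we have $\kappa\nu''=O_j(1)$ and
$$
\nu'=(1-\theta)\frac B2+\theta\bigl(\nu_*+O(1/j)\bigr),\qquad\theta=jl\tau'.
$$
For large $j$, the point $\nu_*+O(1/j)$ is the holonomy of a structure $\vartheta_*$ whose angles are bounded below independently of $j$. So $(1-\theta)\vartheta+\theta\vartheta_*$ is a strict structure with holonomy $\nu'$. Its angles are at least $4\pi|\tau|$ if $j$ is large, and its volume tends to $V$ as $\tau\to0$.

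Use this structure to compute $Z$. Apply \eqref{eq.gauss} and Lemma \ref{lem.phi}(b), with $\b_c$ replaced by $\b_c-|\tau|\operatorname{sgn}x_c(t)$. Given $\e>0$, the integrand is at most
$$
\exp\Bigl(-\frac{V-\e}{2\pi|\tau|}-|\tau|\kappa\sum_c|x_c(t)|\Bigr)
$$
for $\tau\in\Sigma_\delta$ with $\delta$ small. Integration over $t$ costs only a power of $|\tau|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.nahm}]
By (N3), $H_\mu(\xi+\tau B/2,\tau)$ has period $1$ in $\tau$ and in each coordinate of $\xi$. Hence $H_\mu(\nu_0+\tau\hat e_i+se_*,\tau)$ has period $1$ in $\tau$. Take the constant term in $s$ in Proposition \ref{prop.bil}. By \eqref{eq.nu0} and Lemma \ref{lem.small}, we obtain a finite sum
\begin{equation}\label{eq.pair}
f(-1/\tau)=\sum_iy_i(\tau)c_i(\tau)\qquad\text{on }\calR\cap\BH .
\end{equation}
Here the $y_i$ are meromorphic on $\BH$ with period $1$, and the $c_i$ are meromorphic on $\calR$ and $V$-small.

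The vector $c=(c_i)$ is nonzero, because $f\neq0$. Let $R\geq1$ be minimal such that $c(\tau),\dots,c(\tau+R)$ are linearly dependent over the meromorphic functions on $\calR$. Some maximal minor of $c(\tau),\dots,c(\tau+R-1)$ is nonzero. So is its translate, which is a minor of $c(\tau+1),\dots,c(\tau+R)$. Therefore
$$
c(\tau)=\sum_{j=1}^R\lambda_j(\tau)\,c(\tau+j).
$$
By Cramer's rule, $\lambda_j$ is a linear combination of the $c_i(\tau)$. Its coefficients are rational expressions in the entries of $c(\tau+1),\dots,c(\tau+R)$, and these entries are meromorphic on $\Re\tau>-1$. Hence $\lambda_j$ is $V$-small. Pairing with the periodic vector $(y_i)$ and using \eqref{eq.pair} gives \eqref{eq.rec}.

Finally, put $\tau=e^{i\chi}/N$ and $w=-1/\tau=-Ne^{-i\chi}$. Then $-1/(\tau+j)=w/(1-jw)$. For fixed small $\chi>0$, we have $f(w)\to1$ as $N\to\infty$. So for every $\e>0$ and all small $\chi>0$, \eqref{eq.rec} gives
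$$
\liminf_{N\to\infty}\frac{2\pi}N\log\max_{1\le j\le R}\Bigl|f\Bigl(\frac w{1-jw}\Bigr)\Bigr|\geq V-\e .
$$
Since there are only finitely many $j$, it follows that $\gr(f)\geq V$.
\end{proof}

\section{Proof of Theorem \ref{thm.angles}}\label{sec.angles}

\subsection{Convex labelings}

Let $G$ be a simple $2$-connected plane graph with root $r$. A \emph{convex labeling} assigns a number $\omega_c\in[0,\pi]$ to each corner not at $r$, such that:
\begin{itemize}
\item the labels at each vertex other than $r$ add up to $2\pi$;
\item the sum of $\pi-\omega_c$ over the labeled corners of a face is at most $2\pi$, with equality if the face does not contain $r$.
\end{itemize}
These conditions give $\sum_c\omega_cx_c=\pi B$ on pinned states. Recall that $A(u,\cdot)=\sum_cx_{c^-}(u)x_c$. So for any real pinned state $u$, the formulas
\begin{equation}\label{eq.angles}
\a_c=x_c(u),\qquad\b_c=\omega_c-x_{c^-}(u),\qquad\g_c=\pi-\a_c-\b_c
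\end{equation}
define a balanced angle structure, provided that these numbers are nonnegative.

\begin{lemma}\label{lem.ear}
If a $2$-connected subgraph containing $r$ has a convex labeling, then so does $G$. The labels can be kept in every face of the subgraph that is also a face of $G$.
\end{lemma}

\begin{proof}
We obtain $G$ from the subgraph by adding ears. Each ear is a path that joins two corners $c_1,c_2$ of a face $p$, and divides $p$ into faces $p_1,p_2$. Label the corners at its interior vertices by $\pi$. Let $s_i$ be the sum of $\pi-\omega$ over the old labeled corners in $p_i$, other than $c_1$ and $c_2$.

Suppose that neither end of the ear is $r$. Then $s_1+s_2\le\omega_{c_1}+\omega_{c_2}$, with equality if $r\notin p$. We may assume $r\notin p_1$. Split each of $\omega_{c_1},\omega_{c_2}$ into two nonnegative parts, so that $p_1$ receives $s_1$ in total. Then the sum for $p_1$ is $2\pi$. The sum for $p_2$ is at most $2\pi$, with equality if $r\notin p$.

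Suppose that $c_2$ is at $r$. Then $s_1+s_2+\pi-\omega_{c_1}\le2\pi$. We may assume $s_2\le s_1$, so that $s_2\le\pi$. Give all of $\omega_{c_1}$ to $p_1$. Both sums are then at most $2\pi$.
\end{proof}

\subsection{The three cases}

Let $G$ be irreducible. In Cases 2 and 3 we will find three corners whose angles are $\pi/6,\pi/6,2\pi/3$ in some order, while every other corner has a zero angle. The volume is then
$$
3\bigl(2\Lambda(\pi/6)+\Lambda(2\pi/3)\bigr)=6\Lambda(\pi/3)=\Vol(4_1).
$$

\medskip\noindent
{\bf Case 1:} $G$ is a polygon. Take any root, all labels equal to $\pi$, and $u=0$.

\medskip\noindent
{\bf Case 2:} $G$ contains a subdivision of $K_4$. Then there are a closed disc $\Delta$ bounded by a cycle, a vertex $r\notin\Delta$, and three paths from $r$ to $\partial\Delta$. The paths are disjoint except at $r$, and meet $\Delta$ only at their ends, which we call the feet. Choose this configuration so that $\Delta$ contains as few faces as possible.

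We claim that $\Delta$ is a face. Otherwise, by $2$-connectivity, a path through its interior joins two distinct boundary vertices $v_1,v_2$. It cuts $\Delta$ into discs $\Delta_1,\Delta_2$, where $\Delta_1$ contains at least as many feet as $\Delta_2$. If $\Delta_1$ contains all three feet, this contradicts minimality. If not, it contains two, and $v_1,v_2$ are not both feet. Prolong the third path along $\partial\Delta\cap\Delta_2$ to a $v_i$ that is not a foot. Again $\Delta_1$ contradicts minimality.

So $\Delta$ is a face $p$. Label the subgraph formed by $\partial p$ and the three paths as follows. At each foot, put $\pi/3$ inside $p$ and $5\pi/6$ at the other two corners. Put $\pi$ at all remaining corners away from $r$. This labeling is convex, and we extend it to $G$ by Lemma \ref{lem.ear}.

Let $u$ equal $\pi/6$ at $p$ and $0$ elsewhere. By \eqref{eq.angles}, the corners of $p$ have angles $(\pi/6,\pi/6,2\pi/3)$ at the feet, and $(\pi/6,5\pi/6,0)$ at its other vertices. All other corners have angles $(0,\omega_c,\pi-\omega_c)$.

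\medskip\noindent
{\bf Case 3:} $G$ is not a polygon and contains no subdivision of $K_4$. By a \emph{theta} we mean three internally disjoint paths with the same two ends.

In any theta of $G$, the interiors of different paths lie in different components of the complement of the two ends. Indeed, a shortest path joining two different interiors would complete a subdivision of $K_4$. At least two of the interiors are nonempty, since $G$ is simple. As $G$ is irreducible, we conclude:
\begin{equation}\label{eq.theta}
\text{the two ends of a theta in $G$ are never adjacent.}
\end{equation}
Since $G$ is $2$-connected and not a polygon, it contains a theta. Let $r$ and $v$ be its ends, and take $r$ as the root. By \eqref{eq.theta}, $r$ and $v$ are not adjacent, and $G-\{r,v\}$ has at least three components. So there are three corners at $v$ whose two edges lead to different components. We call them \emph{special}. Their faces contain $r$.

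By \cite{LEC}, $G$ has an acyclic orientation with unique source $r$ and unique sink $v$. Call a corner \emph{straight} if one of its edges enters its vertex and the other leaves it. Each vertex other than $r,v$ has at least two straight corners, and each face has at least two corners that are not straight. By Euler's formula these account for all $2E$ corners, so each of these numbers is exactly two. Label the straight corners by $\pi$, the special corners by $2\pi/3$, and all others by $0$. This is a convex labeling.

We claim that $c^+$ is straight for every corner $c=(p,v)$ at $v$. Suppose that $c^+=(p,w)$ is not. Then $w\neq r$, and $\partial p$ consists of the edge $wv$ and a directed path $Q$ from $w$ to $v$. Take a directed path from $r$ to $w$. By acyclicity it meets $Q$ only at $w$. Join it at $r$ to a path from $r$ to $v$ that runs through a component of $G-\{r,v\}$ not containing $w$. Together with $Q$ and the edge $wv$, this gives a theta with adjacent ends $w$ and $v$. This contradicts \eqref{eq.theta}.

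Let $u$ equal $\pi/6$ at $v$ and $0$ elsewhere. This is a pinned state, since $v$ is not adjacent to $r$. By \eqref{eq.angles}, the special corners have angles $(\pi/6,2\pi/3,\pi/6)$, and the other corners at $v$ have angles $(\pi/6,0,5\pi/6)$. Each corner that follows a corner at $v$ has angles $(0,5\pi/6,\pi/6)$. All remaining corners have angles $(0,\omega_c,\pi-\omega_c)$. Theorem \ref{thm.angles} follows. \qed

\begin{thebibliography}{BGP}

\bibitem[AK]{AK} J.~E. Andersen and R.~Kashaev, \emph{A TQFT from quantum Teichm\"uller theory}, Comm. Math. Phys. \textbf{330} (2014).

\bibitem[An]{An} G.~E. Andrews, \emph{Knots and $q$-series}, Ramanujan 125, Contemp. Math. \textbf{627} (2014).

\bibitem[Ar]{Ar} C.~Armond, \emph{The head and tail conjecture for alternating knots}, Algebr. Geom. Topol. \textbf{13} (2013).

\bibitem[AD1]{AD1} C.~Armond and O.~Dasbach, \emph{Rogers--Ramanujan type identities and the head and tail of the colored Jones polynomial}, arXiv:1106.3948.

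\bibitem[AD2]{AD2} C.~Armond and O.~Dasbach, \emph{The head and tail of the colored Jones polynomial for adequate knots}, Proc. Amer. Math. Soc. \textbf{145} (2017).

\bibitem[BO]{BO} P.~Beirne and R.~Osburn, \emph{$q$-series and tails of colored Jones polynomials}, arXiv:1601.05577.

\bibitem[BGP]{BGP} F.~Ben Aribi, F.~Gu\'eritaud and E.~Piguet-Nakazawa, \emph{Geometric triangulations and the Teichm\"uller TQFT volume conjecture for twist knots}, Quantum Topol. \textbf{14} (2023).

\bibitem[CM]{CM} K.~Cho and K.~Matsumoto, \emph{Intersection theory for twisted cohomologies and twisted Riemann's period relations I}, Nagoya Math. J. \textbf{139} (1995).

\bibitem[DL]{DL} O.~Dasbach and X.-S. Lin, \emph{On the head and the tail of the colored Jones polynomial}, Compos. Math. \textbf{142} (2006).

\bibitem[Fa]{Fa} L.~D. Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group}, Lett. Math. Phys. \textbf{34} (1995).

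\bibitem[GK]{GK} S.~Garoufalidis and R.~Kashaev, \emph{From state integrals to $q$-series}, Math. Res. Lett. \textbf{24} (2017).

\bibitem[GL]{GL} S.~Garoufalidis and T.~T.~Q. L\^e, \emph{Nahm sums, stability and the colored Jones polynomial}, Res. Math. Sci. \textbf{2} (2015). Theorem numbers refer to arXiv:1112.3905.

\bibitem[GV1]{GV1} S.~Garoufalidis and T.~Vuong, \emph{A stability conjecture for the colored Jones polynomial}, arXiv:1310.7143.

\bibitem[GV2]{GV2} S.~Garoufalidis and T.~Vuong, \emph{Alternating knots, planar graphs and $q$-series}, Ramanujan J. \textbf{36} (2015).

\bibitem[GW]{GW} S.~Garoufalidis and C.~Wheeler, \emph{Modular $q$-holonomic modules}, arXiv:2203.17029.

\bibitem[GZ]{GZ} S.~Garoufalidis and D.~Zagier, \emph{Knots and their related $q$-series}, SIGMA \textbf{19} (2023).

\bibitem[JU]{JU} C.~Jennings-Shaffer and A.~K. Uncu, \emph{Agentic $q$-series and modular forms}, arXiv:2612.40125.

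\bibitem[KO]{KO} A.~Keilthy and R.~Osburn, \emph{Rogers--Ramanujan type identities for alternating knots}, J. Number Theory \textbf{161} (2016).

\bibitem[LZ]{LZ} R.~Lawrence and D.~Zagier, \emph{Modular forms and quantum invariants of $3$-manifolds}, Asian J. Math. \textbf{3} (1999).

\bibitem[LEC]{LEC} A.~Lempel, S.~Even and I.~Cederbaum, \emph{An algorithm for planarity testing of graphs}, Theory of Graphs (Rome, 1966), Gordon and Breach, 1967.

\bibitem[OS]{OS} R.~Osburn and M.~Storzer, \emph{Arborescent links and modular tails}, arXiv:2504.18060.

\bibitem[Ri]{Ri} I.~Rivin, \emph{Euclidean structures on simplicial surfaces and hyperbolic volume}, Ann. of Math. \textbf{139} (1994).

\bibitem[VZ]{VZ} M.~Vlasenko and S.~Zwegers, \emph{Nahm's conjecture: asymptotic computations and counterexamples}, Commun. Number Theory Phys. \textbf{5} (2011).

\bibitem[WZ]{WZ} H.~Wilf and D.~Zeilberger, \emph{An algorithmic proof theory for hypergeometric (ordinary and ``$q$'') multisum/integral identities}, Invent. Math. \textbf{108} (1992).

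\end{thebibliography}
\end{document}
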